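\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\bk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbX}{\mathbb{X}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\Gm}{\mathbb{G}_{\mathbf m}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\scA}{\mathscr{A}}
\newcommand{\scD}{\mathscr{D}}
\newcommand{\scS}{\mathscr{S}}
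\newcommand{\scW}{\mathscr{W}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakb}{\mathfrak{b}}
\newcommand{\frakn}{\mathfrak{n}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakt}{\mathfrak{t}}
\newcommand{\wg}{\widetilde{\mathfrak{g}}}
\newcommand{\wN}{\widetilde{\mathcal{N}}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\rs}{\mathrm{rs}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\lotimes}{\otimes^{L}}

\title[Braid group kernels in all characteristics]{Kernels of the braid group action on Springer resolutions in all characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bezrukavnikov and Riche showed that, once the primes up to the Coxeter number are inverted, the element $T_w$ of the braid group acts on coherent sheaves on the Grothendieck resolution through the structure sheaf of a component $Z_w$ of the Steinberg variety. We prove this over $\Z$. We show that the $Z_w$ and their parabolic analogues are normal and Cohen--Macaulay in every characteristic; in characteristic zero the parabolic case solves a problem of Wu. The same method gives Broer's vanishing theorem, and a tilting generator on the Springer resolution, over $\Z$. Finally we show that $Z_w$ need not have rational singularities, and need not be Frobenius split.
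\end{abstract}

\maketitle

\section*{Introduction}

\subsection{}

This paper determines the kernels of the braid group action of Bezrukavnikov and Riche \cite{BR} without any assumption on the characteristic.

Let $G$ be a split, simply-connected, semi-simple group, with Weyl group $W$ and Coxeter number $h$. Let $\wg\to\frakg^*$ be its Grothendieck resolution, and $\wN\subset\wg$ the cotangent bundle of its flag variety. The irreducible components $Z_w$ of the Steinberg variety $\wg\times_{\frakg^*}\wg$ are indexed by $W$. The structure sheaves of those attached to simple reflections, together with line bundles, define an action of the extended affine braid group on $\calD^b\Coh(\wg)$ and $\calD^b\Coh(\wN)$. The main theorem of \cite{BR} identifies the kernel of $T_w$ with $\calO_{Z_w}$, and shows that $Z_w$ is Cohen--Macaulay, over $\Z[\frac1{h!}]$. Its proof uses localization of Lie algebra representations in characteristic $p>h$. In \cite[Remark 2.2.2(1)]{BR} the authors suggest that this bound is unnecessary, and leave open whether $Z_w$ is normal.

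We prove that \emph{the kernel of $T_w$ is $\calO_{Z_w}$ over $\Z$, and that $Z_w$ is flat over $\Z$ with normal Cohen--Macaulay fibers}. The same properties hold for the components $Z^I_w$ of $\wg_I\times_{\frakg^*}\wg$, where $\wg_I$ is any parabolic Grothendieck resolution (Theorem \ref{thm:main}). The analogy with Schubert varieties ends there. For $\mathrm{SL}_{2k}$ with $k\geq17$, some $Z_w$ fails to have rational singularities in characteristic zero, and some $Z_w$ fails to be Frobenius split in each positive characteristic (Theorem \ref{thm:sing}).

\subsection{}

We now compare these results with earlier work, and mention some consequences.

For $p\leq h$, certain $w$ in parabolic subgroups of rank two were treated by Riche \cite{Ri}. In characteristic zero, Breuil, Hellmann and Schraen \cite{BHS} deduced the normality of $Z_w$ from \cite{BR}, and showed that the $Z_w$ are local models for the trianguline variety. Wu \cite{Wu} extended their local model to non-regular Hodge--Tate weights, where the relevant varieties are the $Z^I_w$. He proved a unibranch property, and recorded as unsolved whether these varieties are normal or Cohen--Macaulay \cite[\S1.2]{Wu}. Theorem \ref{thm:main} answers both questions positively. By Wu's local model, the trianguline variety is therefore normal and Cohen--Macaulay at points with generic locally algebraic parameter.

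Broer \cite{Br} determined the line bundles on $\wN$ with no higher cohomology in characteristic zero. After work of Andersen and Jantzen \cite{AJ}, his vanishing theorem was proved in good characteristic by Kumar, Lauritzen and Thomsen \cite{KLT}, using Frobenius splitting. We prove it over $\Z$, hence also for bad primes. Likewise, Bezrukavnikov and Mirkovi\'c \cite{BM} constructed a tilting generator on $\wg$ and $\wN$ over $\Z[\frac1{h!}]$, and Mautner and Riche \cite{MR} obtained related $\Ext$-vanishing results in good characteristic. We obtain a tilting generator over $\Z$. Both statements form Theorem \ref{thm:vanishing}.

Our proof uses no representation theory of Lie algebras. It has two main steps. First, we use the \emph{affine} braid group to show that a large class of kernels has no cohomology in positive degrees. This adapts the Wakimoto filtration argument of Arkhipov and Bezrukavnikov \cite{AB}; the reflection functors involved come from \cite{BM}, and were applied to exotic sheaves in \cite{Do,MR}. Second, we use duality to show that the structure sheaf of the Steinberg variety is a direct summand of a Bott--Samelson kernel. This is a coherent counterpart of a familiar property of the big projective object in Soergel's theory \cite{So}. The overall plan, to show that the kernel is a sheaf and then that it is globally generated, is that of \cite[\S2]{BR}.

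\subsection{Contents of the paper}

Section \ref{sec:reminder} fixes notation and states what we use from \cite{BR}. In Section \ref{sec:kernels} we prove the main theorem, first over a field and then over $\Z$. Section \ref{sec:vanishing} treats cohomology vanishing and tilting generators. In Section \ref{sec:sing} we show that the singularities of $Z_w$ are not rational in general.

\section{Reminder on the action}\label{sec:reminder}

\subsection{Notation}

Let $T\subset B\subset G$ be a split maximal torus and a Borel subgroup, all defined over $\Z$. Let $\frakt\subset\frakb\subset\frakg$ be the Lie algebras, $\frakn$ the Lie algebra of the unipotent radical of $B$, and $\calB=G/B$. We put $d=\dim G$ and $r=\dim T$. Let $\Phi$ be the root system, $\Phi^+$ the roots of $\frakg/\frakb$, $\bbX$ the weight lattice, $\rho$ the half sum of $\Phi^+$, and $\scS\subset W$ the simple reflections. For $\beta\in\Phi$ we have a root subgroup $u_\beta$, a root vector $e_\beta$, and the element $h_\beta=d\beta^\vee(1)$ of $\frakt$. As $G$ is simply connected, $h_\beta$ is nonzero in every characteristic.

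Throughout, $\bk$ is an algebraically closed field of arbitrary characteristic $p\geq0$. Schemes are over $\bk$ unless we say otherwise, and an index indicates the base ring when needed. We write $\calD^{\leq0}$ for the complexes with no cohomology sheaves in positive degrees.

For $I\subset\scS$, let $P_I\supset B$ be the parabolic subgroup, $\frakp_I$ its Lie algebra, $\frakn_I$ the Lie algebra of its unipotent radical, and $w_I$ the longest element of $W_I=\langle I\rangle$. We put $w_0=w_\scS$. Set
\[
\wg_I=\{(X,gP_I)\in\frakg^*\times G/P_I \mid X_{|g\cdot\frakn_I}=0\},\qquad \wg=\wg_\varnothing .
\]
Thus $\wg_\scS=\frakg^*$. The variety $\wg_I$ is smooth of dimension $d$, and its canonical bundle is trivial by adjunction. It carries an action of $G\times\Gm$, with $\Gm$ scaling $X$. We have projective morphisms
\[
\pi_I:\wg\to\wg_I,\qquad q_I=\pi_I\times\Id:\wg\times\wg\to\wg_I\times\wg,
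\]
and we put $\pi=\pi_\scS$. The morphism $\nu:\wg\to\frakt^*$, $(X,gB)\mapsto(g^{-1}\cdot X)_{|\frakt}$, is smooth, and $\wN=\nu^{-1}(0)$. Let $\wg_\rs$ be the open set of points $x$ with $\nu(x)(h_\beta)\neq0$ for all $\beta\in\Phi$. For $\lambda\in\bbX$ we have a line bundle $\calO(\lambda)$ on $\wg$, which is ample if $\lambda$ is strictly dominant.

\subsection{Steinberg varieties}

Let $Z=\wg\times_{\frakg^*}\wg$. A point of $Z$ has \emph{position} $w\in W$ if its image in $\calB\times\calB$ lies in the $G$-orbit of $(wB,B)$. The inverse image $Z^0_w\subset Z$ of this orbit is a vector bundle over it, with fiber $(\frakg/(\frakn+w\cdot\frakn))^*$. It is smooth and irreducible of dimension $d$, and $\nu(y)=w\nu(x)$ for $(x,y)\in Z_w^0$. We set
\[
Z_w=\overline{Z^0_w},\qquad Z_w^I=q_I(Z_w),\qquad Z'_w=Z_w\cap(\wN\times\wg).
\]
The first two have the reduced structure, and the intersection is scheme-theoretic. Since $\nu\circ p_2=w\circ\nu\circ p_1$ on $Z_w$, the scheme $Z_w'$ lies in $\wN\times\wN$. The same definitions are used over $\Z$.

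For $I\subset J\subset\scS$ put $Y_{I,J}=\wg_I\times_{\wg_J}\wg$. We also put $\Xi_J=\calO_{Y_{\varnothing,J}}$, a sheaf on $\wg\times\wg$. In particular $\Xi_\scS=\calO_Z$.

\begin{lem}\label{lem:Y}
The scheme $Y_{I,J}$ is the disjoint union of the locally closed subsets $q_I(Z^0_v)\cong Z_v^0$, where $v\in W_J$ is minimal in $vW_I$. It is a local complete intersection of dimension $d$ with trivial dualizing sheaf, and the fiber product defining it is Tor-independent. The morphisms $\pi_I$ are surjective.
\end{lem}

\begin{proof}
The $G$-orbits on $G/P_I\times_{G/P_J}\calB$ are those of the points $(vP_I,B)$, for $v$ as stated. The orbit of $(vB,B)$ maps isomorphically onto that of $(vP_I,B)$, and $\frakn+v\cdot\frakn_I=\frakn+v\cdot\frakn$. This gives the first claim. Now $Y_{I,J}$ is the inverse image of the diagonal of $\wg_J\times\wg_J$, and has the expected dimension. So it is locally defined by a regular sequence, and the second claim follows by adjunction. Finally $\dim Y_{\varnothing,I}=d$, so the proper morphism $\pi_I$ is generically finite, hence surjective.
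\end{proof}

We call $q_I(Z^0_{w_Jw_I})$ the \emph{open cell} of $Y_{I,J}$. It is the inverse image of the open orbit.

\subsection{Simple reflections}\label{ss:simple}

Let $s=s_\alpha\in\scS$, and let $(X,B)\in\wg$. We have $u_\alpha(c)\cdot e_{-\alpha}=e_{-\alpha}+ch_\alpha-c^2e_\alpha$, so $(X,u_\alpha(c)B)$ lies in $\wg$ if and only if
\[
c\,\bigl(X(h_\alpha)-cX(e_\alpha)\bigr)=0 .
\]
The two factors define the two components $\Delta\wg$ and $Z_s$ of $Y_{\varnothing,\{s\}}$. Each projection $p_i:Z_s\to\wg$ is the blow-up of the smooth subvariety
\[
F_s=G\times^B\{X\in(\frakg/\frakn)^*\mid X(h_\alpha)=X(e_\alpha)=0\}
\]
of codimension $2$ (see also \cite[\S1.4]{Ri}). In particular
\begin{equation}\label{eq:blowup}
R(p_i)_*\calO_{Z_s}\cong\calO_{\wg}\qquad(i=1,2)
\end{equation}
equivariantly. This also holds over $\Z$. Outside $F_s$, the variety $Z_s$ is the graph of an involution $f_s$ of $\wg\smallsetminus F_s$.

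\begin{lem}\label{lem:moves}
\begin{enumerate}
\item Let $(x,y)\in Z$ have position $v$, with $y\notin F_s$. If $\nu(y)(h_\alpha)=0$, then $f_s(y)=y$. Otherwise $(x,f_s(y))$ has position $sv$.
\item The $f_s$ define an action of $W$ on $\wg_\rs$. The graph of $w$ is the dense open subset $Z_w\cap(\wg\times\wg_\rs)$ of $Z_w$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The fiber of $\pi_{\{s\}}$ through $y$ is $\{y,f_s(y)\}$. By the equation above, these points are distinct exactly when $\nu(y)(h_\alpha)\neq0$. Consider the projective line in $\calB$ lying over the image of $y$ in $G/P_{\{s\}}$. One of its points has position $v'=\min(v,sv)$ relative to $x$, and all the others have position $sv'$. By $G$-equivariance we may assume that this special point is $B$ and that $x=(X,v'B)$. Then $\frakn\subset\frakn_{\{s\}}+v'\cdot\frakn$, so $X$ vanishes on $\frakn$. Hence $(X,B)$ is one of the points $y$, $f_s(y)$, and the claim follows.

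(2) By (1), for $x\in\wg_\rs$ the point $(x,f_{s_1}\cdots f_{s_n}(x))$ has position $s_1\cdots s_n$. Points of position $1$ lie on the diagonal, so we get an action of $W$. The graph of $w$ is closed in $\wg\times\wg_\rs$, has dimension $d$, and lies in the irreducible variety $Z_w$.
\end{proof}

\subsection{Convolution}

Let $\scD\subset\calD^b\Coh(\wg\times\wg)$ be the full subcategory of complexes supported set-theoretically on $Z$. For $\calF,\calG\in\scD$ and $\calM\in\calD^b\Coh(\wg)$ put
\[
\calF\star\calG=R(p_{1,3})_*(p_{1,2}^*\calG\lotimes p_{2,3}^*\calF),\qquad
F^{\calF}(\calM)=R(p_2)_*(\calF\lotimes p_1^*\calM).
\]
Then $F^{\calF\star\calG}\cong F^\calF\circ F^\calG$. The first formula also defines a left action of $\scD$ on $\calD^b\Coh(\wg_I\times\wg)$, which commutes with $R(q_I)_*$. Lemma \ref{lem:Y} and base change give
\begin{equation}\label{eq:basechange}
F^{\Xi_I}\cong L\pi_I^*\circ R(\pi_I)_*,\qquad Lq_I^*R(q_I)_*\calF\cong\calF\star\Xi_I .
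\end{equation}
The two projections $Z_s\to\wg$ have the same composition with $\pi_J$ whenever $s\in J$. Also, $\calO_{Y_{I,\scS}}$ is the derived inverse image of a sheaf on $\wg_I\times\frakg^*$. So \eqref{eq:blowup} and the projection formula give
\begin{gather}
R(q_I)_*(\calF\star\calO_{Z_s})\cong R(q_I)_*\calF\qquad(s\in I),\label{eq:absorb1}\\
\calO_{Z_s}\star\calO_{Y_{I,\scS}}\cong\calO_{Y_{I,\scS}},\qquad F^{\calO_{Z_s}}(\calO_{\wg})\cong\calO_{\wg}\qquad(s\in\scS).\label{eq:absorb2}
\end{gather}
On each $\wg_I\times\wg$ put $\bD=R\mathcal{H}om(-,\calO)[d]$. Since all canonical bundles are trivial, Grothendieck duality and Lemma \ref{lem:Y} give
\begin{equation}\label{eq:duality}
\bD(\calF\star\calG)\cong\bD\calF\star\bD\calG,\quad
\bD R(q_I)_*\cong R(q_I)_*\bD,\quad
\bD\calO_{Y_{I,J}}\cong\calO_{Y_{I,J}} .
\end{equation}

\subsection{The affine braid group}\label{ss:braid}

Let $W_\aff=W\ltimes\bbX$, and write $t_\lambda$ for the translation by $\lambda$. Let $\scS_\aff\supset\scS$ be the simple reflections and $\Omega$ the subgroup of elements of length $0$. The group $\bB_\aff$ has generators $T_x$ ($x\in W_\aff$), with $T_xT_y=T_{xy}$ when lengths add. There is a homomorphism $\lambda\mapsto\theta_\lambda$ from $\bbX$ to $\bB_\aff$ with $\theta_\lambda=T_{t_\lambda}$ for $\lambda$ dominant. For a simple root $\alpha$ we have $\theta_{\lambda+\alpha}=T_{s_\alpha}\theta_\lambda T_{s_\alpha}$ when $\langle\lambda,\alpha^\vee\rangle=-1$. We abbreviate $\Xi_{\{s\}}$ to $\Xi_s$.

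\begin{thm}[{\cite[\S\S1.3--1.6, 1.10]{BR}}]\label{thm:BR}
Over $\Z$ and over $\bk$, there is a homomorphism $b\mapsto\calK_b$ from $\bB_\aff$ to the isomorphism classes of invertible objects of $(\scD,\star)$ such that
\[
\calK_{T_s}=\calO_{Z_s},\qquad\calK_{T_s^{-1}}=\bD\calO_{Z_s},\qquad\calK_{\theta_\lambda}=\calO_{\Delta\wg}(\lambda)
\]
for $s\in\scS$ and $\lambda\in\bbX$. There are distinguished triangles
\begin{equation}\label{eq:triangles}
\calO_{\Delta\wg}\to\Xi_s\to\calK_{T_s}\xrightarrow{+1},\qquad
\calK_{T_s^{-1}}\to\Xi_s\to\calO_{\Delta\wg}\xrightarrow{+1}.
\end{equation}
\end{thm}

\begin{remark}
We follow the numbering of the first version of \cite{BR}, which excludes $p=2$ in type $\mathbf F_4$ and $p=3$ in type $\mathbf G_2$. The theorem has since been used in all characteristics (see \cite{MR}), and we claim no novelty for these two cases. For completeness, here is how to include them.

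The restriction enters only through \cite[Proposition 1.9.3]{BR}, which is used in \cite[\S1.12]{BR}. That argument needs a $G\times\Gm$-stable open set $U\subset\wg$, with complement of codimension at least $2$, on which the $f_s$ are defined and generate an action of $W$. In place of the regular locus, put
\[
U_0=\wg\smallsetminus\textstyle\bigcup_sF_s,\qquad U_{m+1}=\{x\in U_m\mid f_s(x)\in U_m\text{ for all }s\in\scS\}.
\]
Each $U_m$ has complement of codimension at least $2$, since $f_s$ is an automorphism of $\wg\smallsetminus F_s$. By Lemma \ref{lem:moves}(2), a composition of the $f_s$ depends only on the product in $W$, wherever it is defined. Hence $U_{m+1}=U_m$ for $m=\ell(w_0)$, and $U=U_{\ell(w_0)}$ works. The passage to $\Z$ in \cite[\S1.5]{BR} is unchanged.
\end{remark}

For $s\in\scS_\aff\smallsetminus\scS$ we can write $T_s=bT_tb^{-1}$ with $t\in\scS$ and $b\in\bB_\aff$, by \cite[Lemma 2.1.1]{BM}. We fix such an expression and put $\Xi_s=\calK_b\star\Xi_t\star\calK_{b^{-1}}$. Then \eqref{eq:triangles} holds for all $s\in\scS_\aff$.

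\section{Description of the kernels}\label{sec:kernels}

\subsection{Statement}

\begin{thm}\label{thm:main}
Let the base be $\Z$, or an algebraically closed field of any characteristic. Let $w\in W$, let $w=s_1\cdots s_n$ be a reduced expression, and let $I\subset\scS$.
\begin{enumerate}
\item There are $G\times\Gm$-equivariant isomorphisms
\[
\calO_{Z_{s_1}}\star\cdots\star\calO_{Z_{s_n}}\cong\calO_{Z_w},\qquad
\calO_{Z'_{s_1}}\star\cdots\star\calO_{Z'_{s_n}}\cong\calO_{Z'_w},
\]
where the second convolution is taken on $\wN\times\wN$.
\item We have $R(q_I)_*\calO_{Z_w}\cong\calO_{Z_w^I}$.
\item The schemes $Z_w$ and $Z^I_w$ are normal and Cohen--Macaulay, and $Z'_w$ is Cohen--Macaulay.
\item The schemes $Z_{w,\Z}$, $Z^I_{w,\Z}$ and $Z'_{w,\Z}$ are flat over $\Z$, and their base changes to $\bk$ are $Z_{w,\bk}$, $Z^I_{w,\bk}$ and $Z'_{w,\bk}$.
\end{enumerate}
\end{thm}

By (4), the isomorphisms (1) and (2) persist after base change to any commutative ring. We work over $\bk$ in \S\S\ref{ss:wakimoto}--\ref{ss:normal}, pass to $\Z$ in \S\ref{ss:Z}, and treat $\wN$ in \S\ref{ss:N}. We write
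\[
\calK_w=\calK_{T_w}=\calO_{Z_{s_1}}\star\cdots\star\calO_{Z_{s_n}},\qquad\calK_w^I=R(q_I)_*\calK_w .
\]
The reduced expression gives these objects an equivariant structure.

\subsection{Two categories of kernels}\label{ss:wakimoto}

For $x=t_\lambda v\in W_\aff$, with $v\in W$, put
\[
b_x=\theta_\lambda\,(T_{v^{-1}})^{-1}\in\bB_\aff .
\]
By \eqref{eq:absorb2}, the functor $F^{\calK_{b_x}}$ sends $\calO_{\wg}$ to $\calO(\lambda)$.

\begin{lem}\label{lem:wakimoto}
Let $x\in W_\aff$, $s\in\scS_\aff$ and $\omega\in\Omega$. Then $\calK_{b_x}\star\calK_{T_\omega}\cong\calK_{b_{x\omega}}$, and $\calK_{b_x}\star\Xi_s$ is an extension of $\calK_{b_x}$ and $\calK_{b_{xs}}$, in one order or the other.
\end{lem}

\begin{proof}
If $\lambda$ is strictly dominant, the length formula of \cite{IM} gives $\ell(t_\lambda v)=\ell(t_\lambda)-\ell(v)$. Hence $T_{t_\lambda v}T_{v^{-1}}=\theta_\lambda$, that is, $b_{t_\lambda v}=T_{t_\lambda v}$. So for $\mu$ sufficiently dominant we have $\theta_\mu b_y=T_{t_\mu y}$ for each $y\in\{x,xs,x\omega\}$. It follows that $b_{x\omega}=b_xT_\omega$ and $b_{xs}=b_xT_s^{\pm1}$. Convolve $\calK_{b_x}$ with the first triangle in \eqref{eq:triangles} if the sign is $+$, and with the second if it is $-$.
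\end{proof}

A \emph{Bott--Samelson kernel} is a convolution product, possibly empty, of objects $\Xi_s$ ($s\in\scS_\aff$) and $\calK_{T_\omega}$ ($\omega\in\Omega$). Call a strictly full subcategory of $\scD$ \emph{closed} if it is stable under extensions, direct summands and the shift $[1]$. Let $\scA$ be the smallest closed subcategory containing the Bott--Samelson kernels. Let $\scW$ be the smallest closed subcategory containing all the $\calK_{b_x}$.

\begin{prop}\label{prop:positivity}
\begin{enumerate}
\item We have $\scA\star\scA\subset\scA$, and $\calK_{T_x}\in\scA$ for all $x\in W_\aff$.
\item We have $\scW\star\scA\subset\scW$. In particular $\scA\subset\scW$.
\item If $\calF\in\scW$ and $\lambda$ is dominant, then $F^\calF(\calO(\lambda))\in\calD^{\leq0}$.
\item We have $\scW\subset\calD^{\leq0}$.
\end{enumerate}
\end{prop}

\begin{proof}
Convolution is triangulated in each variable, so the inclusions in (1) and (2) can be checked on generators. The first is then clear, and the second is Lemma \ref{lem:wakimoto}. The first triangle in \eqref{eq:triangles} shows that $\calK_{T_s}$ is an extension of $\Xi_s$ and $\calO_{\Delta\wg}[1]$. Hence $\calK_{T_s}\in\scA$, and (1) follows.

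The objects $\calG$ with $F^\calG(\calO_{\wg})\in\calD^{\leq0}$ form a closed subcategory. It contains the $\calK_{b_x}$, hence $\scW$. If $\lambda$ is dominant then $\theta_\lambda=T_{t_\lambda}$, so $\calG=\calF\star\calK_{\theta_\lambda}$ lies in $\scW$ by (1) and (2). This proves (3).

The morphism $p_2$ is projective on $Z$, and $p_1^*\calO(\rho)$ is relatively ample. By Serre's theorems, for $m\gg0$ the $i$-th cohomology sheaf of $F^\calF(\calO(m\rho))$ is $(p_2)_*(\mathcal H^i(\calF)\otimes p_1^*\calO(m\rho))$, and it is nonzero if $\mathcal H^i(\calF)$ is. So (3) implies (4).
\end{proof}

\subsection{A direct summand of a Bott--Samelson kernel}

\begin{lem}\label{lem:CM}
Let $\calF\in\calD^b\Coh(\wg_I\times\wg)$ have support of dimension at most $d$. If $\calF$ and $\bD\calF$ lie in $\calD^{\leq0}$, then $\calF$ is a Cohen--Macaulay sheaf, all of whose associated points have dimension $d$.
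\end{lem}

\begin{proof}
If $\calG$ is a coherent sheaf with support of codimension at least $d$, then $\mathcal{E}xt^i(\calG,\calO)=0$ for $i<d$. So $\calF\in\calD^{\leq0}$ implies $\bD\calF\in\calD^{\geq0}$, and $\bD\calF$ is a sheaf. By symmetry $\calF$ is a sheaf. Thus $\mathcal{E}xt^i(\calF,\calO)=0$ for $i\neq d$, which is the claim.
\end{proof}

\begin{prop}\label{prop:summand}
Let $I\subset\scS$.
\begin{enumerate}
\item We have $\Xi_I\in\scA$.
\item We have $R(q_I)_*\scW\subset\calD^{\leq0}$.
\item Let $J\supset I$, and let $w_Jw_I=s_1\cdots s_n$ be a reduced expression. Then
\[
R(q_I)_*(\Xi_{s_1}\star\cdots\star\Xi_{s_n})\cong\calO_{Y_{I,J}}\oplus\calM',
\]
where $\calM'$ is a sheaf whose support does not meet the open cell of $Y_{I,J}$.
\end{enumerate}
\end{prop}

\begin{proof}
We show that $(1)\Rightarrow(2)\Rightarrow(3)$ for each fixed $I$. This suffices: (1) is trivial for $I=\varnothing$, and (3) for the pair $(\varnothing,J)$ gives (1) for $J$.

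Assume (1), and let $\calF\in\scW$. By \eqref{eq:basechange} and Proposition \ref{prop:positivity}, $Lq_I^*R(q_I)_*\calF\cong\calF\star\Xi_I$ lies in $\calD^{\leq0}$. As $q_I$ is surjective, $Lq_I^*$ preserves the top degree of a bounded coherent complex, by Nakayama's lemma. This proves (2).

Now assume (2). Put $w=w_Jw_I$ and $Y=Y_{I,J}$, and let $\calM$ be the left-hand side in (3). It is supported on $Y$. It lies in $\calD^{\leq0}$ by (2), and $\bD\calM\cong\calM$ by \eqref{eq:duality}. By Lemma \ref{lem:CM}, it is a sheaf whose associated points are generic points of $Y$. These all lie in $\wg_I\times\wg_\rs$. Over $\wg_\rs$ we have $\Xi_s\cong\calO_{\Delta\wg}\oplus\calO_{Z_s}$. So on $\wg_I\times\wg_\rs$, the sheaf $\calM$ is a sum of direct images of structure sheaves of graphs of elements of $W_J$. The ideal of $Y$ kills these sheaves. Therefore $\calM$ is an $\calO_Y$-module.

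We next construct a section of $\calM$. By base change $\calM=Rq_*\calG$, where
\[
q:\wg^{\,n+1}\to\wg_I\times\wg,\qquad (x_0,\dots,x_n)\mapsto(\pi_I(x_0),x_n),
\]
and $\calG$ is the derived tensor product of the sheaves $p_{i-1,i}^*\Xi_{s_{n+1-i}}$ for $1\leq i\leq n$. These are the structure sheaves of $n$ local complete intersections of codimension $d$. The natural morphism $\calO\to\calG$ gives a $\Gm$-equivariant morphism $\phi:\calO_Y\to\calM$.

We claim that $\phi$ is an isomorphism over the open cell. The intersection of the $n$ subschemes parametrizes a gallery of Borel subgroups of type $(s_n,\dots,s_1)$, together with an element $X\in\frakg^*$ vanishing on the nilradicals of all of them. As $w$ is minimal in $wW_I$, the Bott--Samelson morphism is an isomorphism over the orbit of $(wP_I,B)$; see \cite[\S2.2]{BK}. The gallery over this point consists of the $s_1\cdots s_iB$, and $s_1\cdots s_i\cdot\frakn\subset\frakn+w\cdot\frakn=\frakn+w\cdot\frakn_I$. So the intermediate Borel subgroups impose no further condition on $X$. Thus, over the open cell, the intersection maps isomorphically to $Y$. In particular it has the expected dimension $d$ there, so $\calG$ is its structure sheaf. The claim follows.

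Let $\psi$ be the composition
\[
\calM\cong\bD\calM\xrightarrow{\bD\phi}\bD\calO_Y\cong\calO_Y .
\]
It is also an isomorphism over the open cell. So the function $f=\psi\circ\phi\in\Gamma(Y,\calO_Y)$ is invertible on the open cell. Let $f_0$ and $\psi_0$ be the components of $f$ and $\psi$ of weight zero for $\Gm$. Then $f_0$ is the restriction of $f$ to the zero section $G/P_I\times_{G/P_J}\calB$. This is a connected smooth projective variety which meets the open cell, so $f_0$ is a nonzero constant. Since $\phi$ is equivariant, $\psi_0\circ\phi=f_0$. Hence $\phi$ is a split injection, and its cokernel vanishes on the open cell.
\end{proof}

\subsection{The kernels are structure sheaves}\label{ss:cyclic}

\begin{lem}\label{lem:KCM}
The object $\calK_w^I$ is a Cohen--Macaulay sheaf. Its only associated point is the generic point of $Z_w^I$.
\end{lem}

\begin{proof}
We have $\calK_w\in\scA\subset\scW$. By \eqref{eq:duality},
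\[
\bD\calK_w\cong\calK_{T_{s_1}^{-1}\cdots T_{s_n}^{-1}}=\calK_{b_w}\in\scW .
\]
So Proposition \ref{prop:summand}(2) and Lemma \ref{lem:CM} show that $\calK_w^I$ is a Cohen--Macaulay sheaf of pure dimension $d$. Its associated points are generic points of $Y_{I,\scS}$, so they lie over $\wg_\rs$. There $\calK_w$ is the structure sheaf of the graph of $w$, by Lemma \ref{lem:moves}(2).
\end{proof}

\begin{prop}\label{prop:generated}
The sheaf $\calK_w^I$ is a quotient of $\calO_{Y_{I,\scS}}$.
\end{prop}

\begin{proof}
Put $Y=Y_{I,\scS}$, and choose a reduced expression $w_0w_I=t_1\cdots t_m$. The first triangles in \eqref{eq:triangles} give a distinguished triangle
\[
\calF\to\Xi_{t_1}\star\cdots\star\Xi_{t_m}\to\calK_{w_0w_I}\xrightarrow{+1}.
\]
By the octahedral axiom, $\calF$ is an iterated extension of the objects
\[
\calO_{Z_{t_1}}\star\cdots\star\calO_{Z_{t_{i-1}}}\star\Xi_{t_{i+1}}\star\cdots\star\Xi_{t_m}\qquad(1\leq i\leq m).
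\]
Hence $\calF\in\scA$. Apply $R(q_I)_*$. By Proposition \ref{prop:summand}(3) and \eqref{eq:absorb1} we get a triangle
\[
R(q_I)_*\calF\to\calO_Y\oplus\calM'\to\calK^I_{w_0}\xrightarrow{+1}.
\]
The only associated point of $\calK^I_{w_0}\cong\calK^I_{w_0w_I}$ lies in the open cell, where $\calM'$ vanishes. So the morphism $\calM'\to\calK^I_{w_0}$ is zero.

Put $u=w_0w^{-1}$, so that $T_w=T_u^{-1}T_{w_0}$. Convolve the last triangle on the left with $\calK_{T_u^{-1}}=\calK_{b_{u^{-1}}}\in\scW$. The third term becomes $\calK_w^I$. The first becomes $R(q_I)_*(\calK_{T_u^{-1}}\star\calF)$, which lies in $\calD^{\leq0}$ by Propositions \ref{prop:positivity}(2) and \ref{prop:summand}(2). So the morphism
\[
(\calK_{T_u^{-1}}\star\calO_Y)\oplus(\calK_{T_u^{-1}}\star\calM')\to\calK_w^I
\]
is surjective on $\mathcal H^0$. It is zero on the second summand. The first summand is $\calO_Y$, by \eqref{eq:absorb2}.
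\end{proof}

By \eqref{eq:blowup} we have equivariant isomorphisms
\begin{equation}\label{eq:section}
R(p_2)_*\calK^I_w\cong F^{\calK_w}(\calO_{\wg})\cong\calO_{\wg}.
\end{equation}
Let $e_w$ be the invariant global section of $\calK_w^I$ corresponding to $1$.

\begin{cor}\label{cor:field}
The section $e_w$ induces an isomorphism $\calO_{Z^I_w}\cong\calK^I_w$. In particular $\calK_w\cong\calO_{Z_w}$ equivariantly, $R(q_I)_*\calO_{Z_w}\cong\calO_{Z_w^I}$, and $Z_w^I$ is Cohen--Macaulay.
\end{cor}

\begin{proof}
The sheaf $\calK_w^I$ is globally generated by Proposition \ref{prop:generated}. By \eqref{eq:section}, each global section is a multiple of $e_w$. So $e_w$ identifies $\calK_w^I$ with the structure sheaf of a closed subscheme. For $I=\varnothing$ this subscheme is generically the graph of $w$, and by Lemma \ref{lem:KCM} it has no other associated point. Hence it is $Z_w$. For general $I$ we deduce that $\calO\to(q_I)_*\calO_{Z_w}$ is surjective. Its kernel is the ideal of $Z^I_w$.
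\end{proof}

\begin{remark}
It follows that the dualizing sheaf of $Z_w$ is $\bD\calK_w\cong\omega_{Z_{s_1}}\star\cdots\star\omega_{Z_{s_n}}$.
\end{remark}

\subsection{Normality}\label{ss:normal}

Since $(q_I)_*\calO_{Z_w}=\calO_{Z^I_w}$, it is enough to prove that $Z_w$ is normal. By Serre's criterion, we must show that it is smooth in codimension one. This is also the strategy of \cite{BHS}. The new difficulty in small characteristic is that distinct positive roots can define the same hyperplane in $\frakt^*$.

For $\xi\in\frakt^*$, the set $\Psi=\{\beta\in\Phi\mid\xi(h_\beta)=0\}$ is stable under its own reflections. It is a root system with positive roots $\Psi^+=\Psi\cap\Phi^+$. We give its Weyl group $W_\Psi$ the corresponding length function and Bruhat order. Each $w\in W$ factors uniquely as $w=w^\Psi w_\Psi$, with $w_\Psi\in W_\Psi$ and $w^\Psi(\Psi^+)\subset\Phi^+$.

Let $s=s_\alpha\in\scS$, and put $\gamma=(w^\Psi)^{-1}\alpha$. Call $s$ \emph{critical} for the coset $wW_\Psi$ if $\gamma\in\Psi$. Equivalently, $(v\xi)(h_\alpha)=0$ for one, hence every, $v\in wW_\Psi$. The following facts are immediate from the definitions.
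\begin{itemize}
\item If $s$ is not critical, then $(sw)^\Psi=sw^\Psi$ and $(sw)_\Psi=w_\Psi$.
\item If $s$ is critical, then $\gamma$ is a simple root of $\Psi$, $(sw)^\Psi=w^\Psi$ and $(sw)_\Psi=s_\gamma w_\Psi$. Moreover $sw>w$ if and only if $s_\gamma w_\Psi>w_\Psi$.
\end{itemize}

\begin{lem}\label{lem:position}
Let $(x,y)\in Z_w$ have position $v$, and let $\Psi$ be attached to $\xi=\nu(x)$. Then $v^\Psi=w^\Psi$ and $v_\Psi\leq w_\Psi$.
\end{lem}

\begin{proof}
We use induction on $\ell(w)$, the case $w=1$ being clear. Write $w=sw'>w'$. The composition of the correspondences $Z_{w'}$ and $Z_s$ is closed and contains the graph of $w$, so it contains $Z_w$. Hence there is a point $y'$ with $(x,y')\in Z_{w'}$ and $(y',y)\in Z_s$. Let $v'$ be the position of $(x,y')$. By induction $v'\in w'W_\Psi$ and $v'_\Psi\leq w'_\Psi$.

If $s$ is not critical for this coset, then $v=sv'$ by Lemma \ref{lem:moves}(1), and we are done. If it is critical, then $v\in\{v',sv'\}$. So $v_\Psi\in\{v'_\Psi,s_\gamma v'_\Psi\}$, while $w_\Psi=s_\gamma w'_\Psi>w'_\Psi$. We conclude by the lifting property of the Bruhat order.
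\end{proof}

\begin{lem}\label{lem:hyperplane}
Let $\beta\in\Phi$, and let $\xi$ be a general point of the hyperplane $\ker h_\beta\subset\frakt^*$. Then $\Psi$ is of type $\mathbf A_1\times\cdots\times\mathbf A_1$ or of type $\mathbf A_2$.
\end{lem}

\begin{proof}
We have $\Psi=\{\gamma\mid h_\gamma\in\bk h_\beta\}$. Suppose that $\Psi$ contains two roots $\gamma,\delta$ which are neither orthogonal nor proportional. The roots in their rational span form an irreducible system of rank two, which is $W$-conjugate to a standard parabolic subsystem. As $G$ is simply connected, the coroot lattice of this subsystem is a direct summand of $X_*(T)$. So $p$ divides the index of $\Z\gamma^\vee+\Z\delta^\vee$ in that lattice. This index is $1$, except for two long coroots in type $\mathbf G_2$, where it is $3$. In that case $p=3$. A long and a short coroot of $\mathbf G_2$ span a sublattice of index $1$ or $2$. So $\Psi$ consists of the six roots of this simple factor whose coroots are long.
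\end{proof}

\begin{prop}
The variety $Z_w$ is smooth in codimension one, hence normal.
\end{prop}

\begin{proof}
For $v\in W$ and a hyperplane $H=\ker h_\beta$, put
\[
D_{v,H}=\{(x,y)\in Z_v^0\mid\nu(x)\in H\}.
\]
This is irreducible of dimension $d-1$. Call a triple $(w,v,H)$ \emph{bad} if $D_{v,H}$ lies in the singular locus of $Z_w$. The variety $Z_w$ is smooth over $\wg_\rs$, and the rest of $Z$ is the union of the $D_{v,H}$. So it suffices to show that there are no bad triples.

Suppose that there is one, and let $\Psi$ be attached to a general point of $H$. We have $v\neq w$, since $Z_w$ is smooth along its open subset $Z^0_w$. So $v^\Psi=w^\Psi$ and $v_\Psi<w_\Psi$, by Lemma \ref{lem:position}. Among all bad triples, choose one for which the length of $w_\Psi$ in $W_\Psi$ is minimal.

The automorphism $\Id\times f_s$ of $\wg\times(\wg\smallsetminus F_s)$ carries the part of $Z_w$ in this open set to that of $Z_{sw}$, by Lemma \ref{lem:moves}(2). With Lemma \ref{lem:moves}(1), this gives two ways to produce bad triples.
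\begin{itemize}
\item[(a)] If $s$ is not critical for $wW_\Psi$, then $(sw,sv,H)$ is bad.
\item[(b)] If $s=s_\alpha$ is critical and $sv>v$, then $(sw,v,H)$ is bad.
\end{itemize}
For (b) we must check that a general point $(x,y)$ of $D_{v,H}$ has $y\notin F_s$. This holds because $sv>v$ gives $e_\alpha\notin\frakt+\frakn+v\cdot\frakn$.

We claim that every left descent of $w_\Psi$ is a left descent of $v_\Psi$. Suppose instead that $\gamma$ is a simple root of $\Psi$ with $s_\gamma w_\Psi<w_\Psi$ and $s_\gamma v_\Psi>v_\Psi$. Let $C$ be the dominant chamber of $\Phi$. The elements $u\in W$ with $u(\Psi^+)\subset\Phi^+$ are those for which $u^{-1}C$ lies in the dominant chamber of $\Psi$. By convexity, any two such chambers are joined by a gallery which crosses no wall of $\Psi$. One of them has $\gamma^\perp$ as a wall. So by a sequence of moves (a), which change neither $w_\Psi$ nor $v_\Psi$, we can arrange that $\alpha=w^\Psi\gamma$ is a simple root of $\Phi$. Then $s=s_\alpha$ is critical and $sv>v$. By (b), the triple $(sw,v,H)$ is bad. As $(sw)_\Psi=s_\gamma w_\Psi$, this contradicts minimality.

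Exchanging the two factors of $\wg\times\wg$ gives the bad triple $(w^{-1},v^{-1},vH)$. With $u=w^\Psi$, its root system is $u\Psi$, and we have $(w^{-1})_{u\Psi}=uw_\Psi^{-1}u^{-1}$ and $(v^{-1})_{u\Psi}=uv_\Psi^{-1}u^{-1}$. Conjugation by $u$ is an isomorphism of Coxeter systems $W_\Psi\to W_{u\Psi}$, so this triple is also minimal. Hence every right descent of $w_\Psi$ is a right descent of $v_\Psi$.

We now apply Lemma \ref{lem:hyperplane}. In type $\mathbf A_1\times\cdots\times\mathbf A_1$, each element is the product of its descents, so $v_\Psi\geq w_\Psi$. In type $\mathbf A_2$, no element strictly below $w_\Psi$ has all of its left and right descents, as one sees for each of the six values of $w_\Psi$. Both cases contradict $v_\Psi<w_\Psi$.
\end{proof}

\subsection{The case of $\Z$}\label{ss:Z}

Define $\calK^I_{w,\Z}$ by the same formulas over $\Z$. Convolution and direct image commute with derived base change. So $\calK^I_{w,\Z}\lotimes_\Z\bk\cong\calK^I_{w,\bk}$ is a sheaf for every $\bk$. By \cite[Lemma 1.4.1]{BR}, a bounded coherent complex on a flat $\Z$-scheme of finite type, whose derived reductions to all $\overline{\mathbb F}_p$ are sheaves, is a sheaf flat over $\Z$. This applies to $\calK^I_{w,\Z}$.

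Formula \eqref{eq:section} holds over $\Z$, and gives an invariant section $e_w$. It generates $\calK^I_{w,\Z}$ at each closed point, by Corollary \ref{cor:field} and Nakayama's lemma. Hence $\calK^I_{w,\Z}\cong\calO_V$ equivariantly, for a closed subscheme $V$ which is flat over $\Z$ and has geometric fibers $Z^I_{w,\bk}$. These fibers are normal and Cohen--Macaulay, hence so is $V$. Finally $V=Z^I_{w,\Z}$, since both are the scheme-theoretic closure of the same generic fiber. This proves all the statements of Theorem \ref{thm:main} about $Z_w$ and $Z_w^I$.

\subsection{The case of $\wN$}\label{ss:N}

Over $\bk$, each $Z^0_v\cap(\wN\times\wg)$ has dimension $d-r$. Since $Z_w$ is Cohen--Macaulay, the $r$ coordinates of $\nu\circ p_1$ form a regular sequence along $Z'_w$. Hence $Z_w'$ is Cohen--Macaulay. As this holds on all geometric fibers, the sequence is also regular over $\Z$, and $Z'_{w,\Z}$ is flat and Cohen--Macaulay.

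Let $i:\wN\to\wg$ be the inclusion, and $\Gamma\subset\wN\times\wg$ its graph. Over either base, regularity of the sequence gives
\[
\calO_{Z_w}\star\calO_\Gamma\cong L(i\times\Id)^*\calO_{Z_w}\cong(\Id\times i)_*\calO_{Z'_w}\cong\calO_\Gamma\star\calO_{Z'_w}.
\]
Applying this to $s_1,\dots,s_n$ and then to $w$, we obtain equivariant isomorphisms
\[
(\Id\times i)_*(\calO_{Z'_{s_1}}\star\cdots\star\calO_{Z'_{s_n}})\cong\calO_{Z_{s_1}}\star\cdots\star\calO_{Z_{s_n}}\star\calO_\Gamma\cong(\Id\times i)_*\calO_{Z'_w}.
\]
The functor $(\Id\times i)_*$ is exact, and fully faithful on sheaves. So $\calO_{Z'_{s_1}}\star\cdots\star\calO_{Z'_{s_n}}\cong\calO_{Z_w'}$. (This last step follows \cite[\S4]{Ri}.) The proof of Theorem \ref{thm:main} is complete.

\section{Cohomology vanishing}\label{sec:vanishing}

\subsection{Statement}

A vector bundle $\calE$ is a \emph{tilting generator} if $\Ext^i(\calE,\calE)=0$ for $i>0$, and $R\Hom(\calE,\calF)\neq0$ for every nonzero quasi-coherent complex $\calF$.

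\begin{thm}\label{thm:vanishing}
Let $R$ be any commutative ring.
\begin{enumerate}
\item If $\langle\lambda,\beta^\vee\rangle\geq-1$ for all $\beta\in\Phi^+$, in particular if $\lambda$ is dominant, then
\[
H^i(\wg_R,\calO(\lambda))=H^i(\wN_R,\calO(\lambda))=0\qquad\text{for all }i>0 .
\]
\item There is a vector bundle on $\wg_\Z$ whose inverse images on $\wg_R$ and on $\wN_R$ are tilting generators.
\end{enumerate}
\end{thm}

\begin{remark}
The condition in (1) is also necessary for vanishing on $\wN_\bk$. In characteristic zero this is \cite[Theorem 2.4]{Br}. In positive characteristic it follows by semicontinuity, applied to each $\Gm$-weight space.
\end{remark}

\subsection{Proof of Theorem \ref{thm:vanishing}}

\begin{prop}\label{prop:acyclic}
Over $\bk$, we have $H^i(\wg,F^\calF(\calO_{\wg}))=0$ for all $\calF\in\scA$ and $i>0$.
\end{prop}

\begin{proof}
By \eqref{eq:basechange}, $L\pi^*R\pi_*F^\calF(\calO_{\wg})\cong F^{\Xi_\scS\star\calF}(\calO_{\wg})$. We have $\Xi_\scS\star\calF\in\scA$ by Proposition \ref{prop:summand}(1), so this object lies in $\calD^{\leq0}$ by Proposition \ref{prop:positivity}(3). Since $\pi$ is surjective, $R\pi_*F^\calF(\calO_{\wg})\in\calD^{\leq0}$. We conclude because $\frakg^*$ is affine.
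\end{proof}

\begin{lem}\label{lem:spread}
Let $\calV$ be a vector bundle on $\wg_\Z$ which has no higher cohomology on $\wg_\bk$, for every $\bk$. Then it has no higher cohomology on $\wg_R$ or on $\wN_R$.
\end{lem}

\begin{proof}
The top nonzero cohomology group of $\calV$ is a finitely generated module over the symmetric algebra $\mathrm S(\frakg_\Z)$, and it commutes with base change. It remains nonzero over some $\overline{\mathbb F}_p$, so it lies in degree $0$. By flatness of $\nu$, the cohomology on $\wg_R$ and on $\wN_R$ is obtained from $R\Gamma(\wg_\Z,\calV)$ by applying $\lotimes_\Z R$ and $\lotimes_{\mathrm S(\frakt_\Z)}R$ respectively. These functors preserve $\calD^{\leq0}$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:vanishing}}]
(1) By Lemma \ref{lem:spread} it suffices to treat $\wg_\bk$. For $\lambda$ dominant, apply Proposition \ref{prop:acyclic} to $\calF=\calK_{\theta_\lambda}$. Otherwise choose a simple root $\alpha$ with $\langle\lambda,\alpha^\vee\rangle=-1$, and put $s=s_\alpha$. The relation $\theta_{s\lambda}=T_s\theta_\lambda T_s$ gives $F^{\calO_{Z_s}}(\calO(\lambda))\cong\calO(s\lambda)$. By \eqref{eq:blowup}, the bundles $\calO(\lambda)$ and $\calO(s\lambda)$ therefore have the same cohomology. The weight $s\lambda=\lambda+\alpha$ again satisfies the hypothesis, since $s$ permutes $\Phi^+\smallsetminus\{\alpha\}$. After finitely many such steps we reach a dominant weight.

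(2) We use the bundles considered in \cite{BM}. For a Bott--Samelson kernel $\calF$ over $\Z$, put $\calE_\calF=F^\calF(\calO_{\wg})$. The proof of Lemma \ref{lem:wakimoto} is valid over $\Z$. It shows that $\calE_\calF$ is an iterated extension of line bundles, hence a vector bundle.

Over $\bk$, the functor $F^{\Xi_s}$ is self-adjoint for $s\in\scS$. This follows from \eqref{eq:basechange}, since $\pi_{\{s\}}^!\cong L\pi_{\{s\}}^*$. By conjugation the same holds for $s\in\scS_\aff$. So the adjoint of $F^\calF$ is $F^{\calF'}$ for another Bott--Samelson kernel $\calF'$. For any Bott--Samelson kernel $\calG$ we get
\[
\Ext^i(\calE_\calF,\calE_\calG)\cong H^i(\wg,F^{\calF'\star\calG}(\calO_{\wg}))=0\qquad(i>0)
\]
by Proposition \ref{prop:acyclic}. By Lemma \ref{lem:spread}, this vanishing also holds on $\wg_R$ and $\wN_R$.

Over $\Z$, the triangulated category generated by all the $\calE_\calF$ is stable under the functors $F^{\Xi_s}$ and $F^{\calK_{T_\omega}}$. By \eqref{eq:triangles} it is stable under $\bB_\aff$, so it contains every $\calO(\lambda)$. Choose an embedding $\calB\subset\mathbb P^m$ given by $\calO(\rho)$. The morphism $\wg\to\mathbb P^m$ is affine, so $\bigoplus_{j=0}^m\calO(j\rho)$ is a generator. It lies in the triangulated category generated by finitely many $\calE_\calF$. Their direct sum is then a tilting generator. Its inverse images remain generators, because $\wg_R\to\wg_\Z$ and $\wN_R\to\wg_\Z$ are affine.
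\end{proof}

\section{Singularities of the components}\label{sec:sing}

\subsection{Statement}

Schubert varieties are normal and Cohen--Macaulay, but they also have rational singularities and are Frobenius split \cite{BK}. Theorem \ref{thm:main} cannot be strengthened in this way.

\begin{thm}\label{thm:sing}
Let $G=\mathrm{SL}_{2k}$ with $k\geq17$. There is $w\in W$ such that $Z_{w,\bk}$ does not have rational singularities if $p=0$, and is neither $F$-rational nor $F$-pure if $p>0$. In the latter case $Z_{w,\bk}$ is not Frobenius split.
\end{thm}

We have not tried to find the smallest rank in which this happens.

\subsection{Proof of Theorem \ref{thm:sing}}

We use a result of Huneke and Watanabe \cite[Theorem 3.1]{HW}. Let $A$ be a local ring of a variety, of dimension $\delta$ and embedding dimension $\epsilon$. If $A$ has rational singularities or is $F$-rational, its multiplicity satisfies $e(A)\leq\binom{\epsilon-1}{\delta-1}$. If $A$ is $F$-pure, then $e(A)\leq\binom{\epsilon}{\delta}$. The second bound thus holds in all three cases.

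Let $P_I$ be the parabolic subgroup with two blocks of size $k$. Then $\dim\frakn_I=k^2$ and $[\frakg,\frakn_I]\subset\frakp_I$. The variety $V=Z^0_{w_I}\cap(\wN\times\wN)$ is irreducible of dimension $d-r$, where $r=2k-1$. Let $\eta$ be its generic point. The ring $A=\calO_{Z,\eta}$ is a complete intersection of dimension $r$, by Lemma \ref{lem:Y}. It is reduced by \cite[Lemma 2.13.1]{BR}.

We compute its embedding dimension. Every closed point of $V$ is conjugate to a point $((X,w_IB),(X,B))$, where $X$ vanishes on $\frakb+w_I\cdot\frakb=\frakp_I$. The scheme $Z$ is the zero locus of $\pi\circ p_1-\pi\circ p_2:\wg\times\wg\to\frakg^*$. At our point, the differential of this morphism has image
\[
(w_I\cdot\frakn)^\perp+\frakn^\perp+\frakg\cdot X=\frakn_I^\perp+\frakg\cdot X=\frakn_I^\perp .
\]
The last equality holds because $X$ vanishes on $[\frakg,\frakn_I]$. So the tangent spaces of $Z$ along $V$ have dimension $d+k^2$. As $\bk$ is perfect, $A$ has embedding dimension $r+k^2$.

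Thus $A$ is the quotient of a regular local ring by a regular sequence of $k^2$ elements of the square of the maximal ideal. Hence $e(A)\geq2^{k^2}$. On the other hand, $e(A)$ is the sum of the multiplicities $e(\calO_{Z_w,\eta})$, over the at most $(2k)!$ components through $\eta$. Each of these rings has dimension $r$ and embedding dimension at most $r+k^2$. If all of them satisfied the bound of Huneke and Watanabe, we would have
\[
2^{k^2}\leq(2k)!\binom{k^2+2k-1}{2k-1}=2k\prod_{j=1}^{2k-1}(k^2+j)\leq(k+1)^{4k}.
\]
This is false for $k\geq17$, since then $2^k>(k+1)^4$. The theorem follows.

\end{document}
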